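\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Sph}{S^{n-1}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\title{Determination of a pair of smooth convex bodies by its cross covariogram}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
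We prove that the cross covariogram determines every pair of convex
bodies of class $C^2_+$ in $\RR^3$ among all pairs of convex bodies,
and that it does so in $\RR^n$ whenever the two bodies avoid an
explicit resonance relation. We also obtain unique factorization
theorems for convolutions of any number of indicator functions of
convex bodies.
\end{abstract}

\section*{Introduction}
We solve the cross covariogram problem for smooth convex bodies of
positive curvature in $\RR^3$, by restricting their Laplace
transforms to complex lines and studying the zeros of the
restrictions. In higher dimension the same method applies to all
such pairs outside an explicitly described exceptional family.

The {\em cross covariogram} of two convex bodies $H,K\subset\RR^n$
is the function
$$g_{H,K}(x)=V(H\cap (K+x))=(\one_H*\one_{-K})(x),$$
where $V$ is the volume and $\one_H$ is the indicator function of
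$H$. Up to a constant factor, it is the density of $X-Y$ for
independent points $X,Y$ uniformly distributed in $H$ and $K$. It
does not change when $(H,K)$ is replaced by $(H+x,K+x)$ or by
$(-K+x,-H+x)$. These pairs are the {\em trivial associates} of
$(H,K)$. The {\em cross covariogram problem} asks whether $g_{H,K}$
determines $(H,K)$ up to trivial associates (see
\cite{Bianchi-polygons}, \cite{Bianchi-Cn}).

When only pairs with $H=K$ are allowed, this is G. Matheron's
covariogram problem. Its answer is positive in the plane, by G.
Averkov and G. Bianchi \cite{Averkov-Bianchi}, and in $\RR^3$, by a
recent preprint of Y. Liu, X. Lu, Q. Sun and K. Yang \cite{LLSY}. It
is negative for $n\geq 4$ \cite{Bianchi-Matheron}, but positive in
every dimension for sufficiently smooth bodies of positive curvature
\cite{Bianchi-Cn}.

For two different bodies, we begin with what is known in the plane.
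G. Bianchi \cite{Bianchi-polygons} proved that a pair of convex
polygons is determined, except for some pairs of parallelograms.
This was a step in his solution of Matheron's problem for polytopes
in $\RR^3$ \cite{Bianchi-polytopes}. He later settled the case of
planar bodies of class $C^8_+$ \cite{Bianchi-Cn}. Here $C^k_+$ means
that the boundary is of class $C^k$ and has positive Gauss
curvature. The latter result uses a theorem of T. Kobayashi
\cite{Kobayashi}: on the complex line through a real vector $u$, the
zeros of the Laplace transform $F_K$ of a smooth body $K$ approach
an arithmetic progression. This progression records the width
$w_K(u)$ of $K$ and a number $\ell_K(u)$, which is half the
logarithm of the ratio of the Gauss curvatures at the two points
with normals $\pm u$.

In dimension $n\geq3$ we know of no earlier theorem for general
smooth pairs. There are two difficulties. On each line one sees the
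union of two progressions, and the way they are shared between the
two bodies could change with the line. Moreover, one still has to
recover a body from the part of the zeros assigned to it.

In this paper we consider, more generally, a convolution
$\one_{K_1}*\cdots*\one_{K_m}$, and we compare it with convolutions
of $m$ {\em arbitrary} convex bodies. We prove that in $\RR^3$ (and
in $\RR^2$) it determines the bodies $K_i$, up to order and
translations, if they are of class $C^2_+$ (Theorem \ref{th-three}).
In any dimension it determines the list of the pairs
$(w_{K_i},\ell_{K_i})$. It determines the bodies themselves if no
two of these pairs are rationally proportional, and proportional
pairs are harmless if they come from translates or from centrally
symmetric bodies (Theorem \ref{th-curved}). There is also a local
form of this criterion, which needs curvature only on a set of
directions of positive measure (Theorem \ref{th-local}). For
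$n\geq4$ we do not decide the remaining proportional case.

The text is arranged as follows. Section \ref{sec-convex} contains
definitions and a lemma on small sections of a convex body. In
Section \ref{sec-zeros} we prove a version in the mean of
Kobayashi's theorem, which requires no smoothness. In Section
\ref{sec-divisors} we pass from lines to $\CC^n$: a divisor with few
points on many lines is small everywhere, and it has no influence on
support functions. Sections \ref{sec-local}, \ref{sec-curved} and
\ref{sec-three} contain the three uniqueness theorems.

Our work continues \cite{Kobayashi} and \cite{Bianchi-Cn}. The
comparison of two transforms through their common divisor is
customary in phase retrieval (see \cite{Sanz-Huang}), and it is also
the starting point of \cite{LLSY}. In dimension three the last step
is a theorem of Q. Han, N. Nadirashvili and Y. Yuan \cite{HNY} on
homogeneous solutions of elliptic equations.

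\section{Convex bodies and curvature functions}\label{sec-convex}

Throughout the paper $n\geq2$ and $\gamma=(n+1)/2$. A convex body is
a compact convex subset of $\RR^n$ with interior points. Our
reference for convex geometry is \cite{Schneider}. We write $h_K$
for the support function of $K$, $w_K(u)=h_K(u)+h_K(-u)$ for its
width and $S_K$ for its surface area measure. On the unit sphere
$\Sph$, ``almost every'' and ``positive measure'' refer to Lebesgue
measure $du$.

By Alexandrov's Theorem, $h_K$ is twice differentiable at almost
every $u\in\Sph$. At such a point we denote by $R_K(u)\geq0$ the
restriction of its Hessian to $u^\perp$, and we put
$$f_K(u)=\det R_K(u),\qquad a_K(u)=(2\pi)^{(n-1)/2}f_K(u)^{1/2}.$$
The function $f_K$ is the density of the absolutely continuous part
of $S_K$ (see e.g. \cite{Hug}). If $K$ is of class $C^2_+$, then
$S_K=f_K\,du$ and $1/f_K$ is the Gauss curvature.

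\begin{definition}
We denote by $\Omega_K$ the set of $u\in\Sph$ such that $f_K(u)$ and
$f_K(-u)$ are defined and positive. For $u\in\Omega_K$ we put
$$\ell_K(u)=\frac12\log\frac{f_K(-u)}{f_K(u)}.$$
\end{definition}

The Laplace transform $F_K(z)=\int_K e^{z\cdot x}\,dx$ is an entire
function on $\CC^n$. It satisfies
\begin{align}\label{growth}
|F_K(z)|\leq V(K)\,e^{h_K(\re z)},\qquad
\lim_{s\to+\infty}\frac{\log F_K(sx)}{s}=h_K(x)\quad(x\in\RR^n).
\end{align}
Let $A_K(u,\delta)$ be the $(n-1)$--volume of the section
$\{x\in K: x\cdot u=h_K(u)-\delta\}$. Then
\begin{align}\label{radon}
F_K(\lambda u)=e^{\lambda h_K(u)}\int_0^\infty
A_K(u,\delta)\,e^{-\lambda\delta}\,d\delta\qquad(\lambda\in\CC).
\end{align}

\begin{lemma}\label{lem-caps}
If $h_K$ is twice differentiable at $u\in\Sph$, then
$\delta^{1-\gamma}A_K(u,\delta)$ is bounded for $\delta>0$, and
$$\lim_{\delta\to0}\delta^{1-\gamma}A_K(u,\delta)=\frac{a_K(u)}{\Gamma(\gamma)},
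\qquad \lim_{s\to+\infty}s^\gamma e^{-sh_K(u)}F_K(su)=a_K(u).$$
\end{lemma}

\begin{proof}
Translate $K$ so that its support point in the direction $u$ is $0$,
and write $R=R_K(u)$. Put
$$K_\delta=\{(y,s)\in u^\perp\times\RR:\ \sqrt\delta\,y-\delta s\,u\in K\},
\qquad Y_\delta=\{y:\ (y,1)\in K_\delta\}.$$
The $(n-1)$--volume of $Y_\delta$ is
$\delta^{1-\gamma}A_K(u,\delta)$. For $v\in u^\perp$ and
$\delta\to0$,
$$q_\delta(v):=\max_{(y,s)\in K_\delta}(v\cdot y-s)
=\delta^{-1}h_K(u+\sqrt\delta\,v)\longrightarrow \tfrac12Rv\cdot v.$$
We claim that $h_{Y_\delta}(v)\to(2Rv\cdot v)^{1/2}$. For each $r>0$
we have $rh_{Y_\delta}(v)\leq1+q_\delta(rv)$. Letting $\delta\to0$
and then minimizing over $r$, we get the required bound for the
upper limit. If $Rv\cdot v=0$ this suffices, because
$h_{Y_\delta}(v)\geq-h_{Y_\delta}(-v)$.

If $Rv\cdot v>0$, scale $v$ so that $\frac12Rv\cdot v=\sigma>1$, and
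let the maximum defining $q_\delta(v)$ be attained at
$(y_\delta,s_\delta)$. Then $y_\delta$ is a subgradient of the
convex function $q_\delta$ at $v$. Hence $y_\delta\to Rv$ and
$s_\delta\to\sigma$. Since $0\in K_\delta$, we have
$y_\delta/s_\delta\in Y_\delta$ for small $\delta$. So
$\liminf h_{Y_\delta}(v)\geq2=\sigma^{-1/2}(2Rv\cdot v)^{1/2}$. By
homogeneity we may let $\sigma\to1$, and the claim follows.

Thus $Y_\delta$ converges to a possibly degenerate ellipsoid of
volume
$$\frac{\pi^{(n-1)/2}}{\Gamma(\gamma)}\det(2R)^{1/2}=\frac{a_K(u)}{\Gamma(\gamma)}.$$
This gives the first limit, and also the boundedness because
$A_K(u,\cdot)$ is bounded. The second limit follows from
(\ref{radon}) by dominated convergence.
\end{proof}

\begin{definition}
A family $(K_1,\ldots,K_m)$ of convex bodies in $\RR^n$ is {\em
determined} if every family $(L_1,\ldots,L_m)$ of convex bodies with
\begin{align}\label{conv}
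\one_{K_1}*\cdots*\one_{K_m}=\one_{L_1}*\cdots*\one_{L_m}
\end{align}
can be renumbered so that each $L_i$ is a translate of $K_i$.
\end{definition}

Equation (\ref{conv}) says that $\prod F_{K_i}=\prod F_{L_i}$. By
evaluating at $0$, by (\ref{growth}) and by Lemma \ref{lem-caps}, it
implies
\begin{align}\label{invariants}
\prod V(K_i)=\prod V(L_i),\qquad \sum K_i=\sum L_i,\qquad
\prod f_{K_i}=\prod f_{L_i}\ \mbox{ a.e.}
\end{align}
In particular the translation vectors in the definition add up to
zero. Therefore $g_{H,K}$ determines $(H,K)$ up to trivial
associates, among all pairs of convex bodies, if and only if the
family $(H,-K)$ is determined.

\begin{remark}
Some hypothesis on the bodies is needed in every dimension. If
$P,Q\subset\RR^{n-1}$ are convex bodies which are not translates,
then the family $(P\times[0,1],\,Q\times[0,2])$ is not determined,
since one can exchange the two intervals.
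\end{remark}

\section{Laplace transforms and their zeros on lines}\label{sec-zeros}

For a convex body $K$ and almost every $u\in\Sph$ we define
$$M_K(\lambda,u)=e^{-i\pi\gamma/2}a_K(u)\,e^{\lambda h_K(u)}
+e^{i\pi\gamma/2}a_K(-u)\,e^{-\lambda h_K(-u)}.$$
For very smooth bodies of positive curvature, $t^{-\gamma}M_K(it,u)$
is the classical leading term of $F_K(itu)$ (see \cite{Herz}). We
need a substitute for this fact which is valid for all convex
bodies. The computation of the energy in the next proof follows S.
Agmon and L. H\"ormander \cite{Agmon-Hormander}.

\begin{proposition}\label{prop-mean}
For every convex body $K$, the functions
$$e_K(T,u)=\frac1T\int_T^{2T}\bigl|t^\gamma F_K(itu)-M_K(it,u)\bigr|^2\,dt$$
tend to zero in measure on $\Sph$ as $T\to\infty$.
\end{proposition}

\begin{proof}
We omit the index $K$. By Lemma \ref{lem-caps} there are compact
sets $\Sigma=-\Sigma\subset\Sph$, with complement of arbitrarily
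small measure, which have the following properties: $h$ is twice
differentiable on $\Sigma$; the function
$\delta^{1-\gamma}A(u,\delta)$ is bounded on
$\Sigma\times(0,\infty)$; and the singular part of $S$ vanishes on
$\Sigma$. Fix such a set.

Take $\chi\in C_c^\infty(0,\infty)$ with $\chi\geq0$, $\chi>0$ on
$[1,2]$ and $\int\chi=1$. Write
$\langle g\rangle_T=T^{-1}\int g(t)\chi(t/T)\,dt$. It is enough to
prove that
\begin{align}\label{goal}
\int_\Sigma\bigl\langle|t^\gamma F(itu)-M(it,u)|^2\bigr\rangle_T\,du\longrightarrow0.
\end{align}
We expand the square and compare each term with
$$b=\int_\Sigma\bigl(a(u)^2+a(-u)^2\bigr)\,du=2(2\pi)^{n-1}S(\Sigma).$$

{\em Step 1.} Since $w(u)>0$, we have
$\langle e^{itw(u)}\rangle_T\to0$. Hence
$\int_\Sigma\langle|M|^2\rangle_T\,du\to b$.

{\em Step 2.} Let $k(s)=\int t^\gamma\chi(t)e^{-its}\,dt$, which is
a Schwartz function. By (\ref{radon}) and Lemma \ref{lem-caps},
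$$\bigl\langle t^\gamma F(itu)e^{-ith(u)}\bigr\rangle_T
=\int_0^\infty T^{\gamma-1}A(u,s/T)\,k(s)\,ds\longrightarrow
\frac{a(u)}{\Gamma(\gamma)}\int_0^\infty s^{\gamma-1}k(s)\,ds,$$
and the convergence is bounded on $\Sigma$. If we insert
$e^{-\eps s}$ in the last integral and let $\eps\to0$, we find that
the limit is
$$a(u)\int t^\gamma\chi(t)(it)^{-\gamma}\,dt=e^{-i\pi\gamma/2}a(u).$$
Replacing $u$ by $-u$ and conjugating, we get
$\langle t^\gamma F(itu)e^{ith(-u)}\rangle_T\to e^{i\pi\gamma/2}a(-u)$.
Therefore
$\int_\Sigma\langle t^\gamma F\,\overline M\rangle_T\,du\to b$.

{\em Step 3.} Let $\varphi\geq0$ be smooth and even on $\Sph$. Put
$\Phi(\xi)=\chi(|\xi|)\varphi(\xi/|\xi|)$ and
$\widehat\Phi(x)=\int\Phi(\xi)e^{i\xi\cdot x}d\xi$. Denote by $\nu$
the outer normal and by $\sigma$ the area measure of $\partial K$.
The divergence theorem gives
$i\xi F(i\xi)=\int e^{i\xi\cdot x}\nu\,d\sigma$. Since
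$2\gamma=2+(n-1)$, we obtain
\begin{align*}
\int\bigl\langle t^{2\gamma}|F(itu)|^2\bigr\rangle_T\,\varphi(u)\,du
&=\frac1T\int_{\RR^n}|\xi|^2|F(i\xi)|^2\Phi(\xi/T)\,d\xi\\
&=\iint T^{n-1}\widehat\Phi(T(x-y))\,\nu(x)\cdot\nu(y)\,d\sigma(y)\,d\sigma(x).
\end{align*}
The inner integral is uniformly bounded, because $\widehat\Phi$ is a
Schwartz function and a ball of radius $r$ has $\sigma$--measure
$O(r^{n-1})$. At $\sigma$--almost every $x$ the normal is unique.
Near such a point, $\partial K$ is the graph over the tangent plane
of a convex function whose gradient tends to zero at $x$. So the
inner integral tends to
$$\int_{\nu(x)^\perp}\widehat\Phi=(2\pi)^{n-1}\int_\RR\Phi(s\nu(x))\,ds
=2(2\pi)^{n-1}\varphi(\nu(x)).$$
The double integral thus tends to $2(2\pi)^{n-1}\int\varphi\,dS$.
Letting $\varphi$ decrease to $\one_\Sigma$, we get
$\limsup\int_\Sigma\langle t^{2\gamma}|F|^2\rangle_T\,du\leq b$.

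By the three steps, the upper limit in (\ref{goal}) is at most
$b-2b+b=0$.
\end{proof}

\begin{notation}\label{not-scales}
Each argument below involves only finitely many convex bodies. By
Proposition \ref{prop-mean} and a diagonal procedure, we can fix a
sequence $T_j\to\infty$ such that, for each of these bodies $K$ and
almost every $u$,
\begin{align}\label{scales}
\lim_{j\to\infty}e_K(2^pT_j,u)=0\qquad\mbox{for all } p\in\ZZ.
\end{align}
Discrete subsets of $\CC$ are counted with multiplicities, and
$\sqcup$ denotes the union with added multiplicities. We write
$n_Z(r)$ for the number of points of $Z$ of modulus at most $r$, and
$Z_K(u)$ for the set of zeros of $\lambda\mapsto F_K(\lambda u)$.
\end{notation}

\begin{definition}
A discrete set $Z$ is {\em thin} if $n_Z(rT_j)=o(T_j)$ for every
$r>0$. We write $Z\approx Z'$ if, for every $\eps>0$, one can remove
thin subsets from $Z$ and $Z'$ and find a bijection between the
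remaining sets which moves each point by less than $\eps$.
\end{definition}

Finite unions and bounded displacements preserve thinness. Hence
$\approx$ is an equivalence relation, and it is compatible with
$\sqcup$.

Let $\theta\in(0,2\pi]$ be congruent to $\pi(\gamma+1)$ modulo
$2\pi$. For $w>0$ and $\ell\in\RR$ we put
$$\Lambda(w,\ell)=\left\{\frac{\ell\pm i(\theta+2\pi k)}{w}:\ k=0,1,2,\ldots\right\}.$$
For $u\in\Omega_K$, the zeros of $M_K(\cdot,u)$ with $\im\lambda>0$
are simple, and they form the upper half of
$\Lambda(w_K(u),\ell_K(u))$.

\begin{proposition}\label{prop-zeros}
For almost every $u\in\Omega_K$ we have
$Z_K(u)\approx\Lambda(w_K(u),\ell_K(u))$.
\end{proposition}

\begin{proof}
Fix $u\in\Omega_K$ satisfying (\ref{scales}). Write
$g(\lambda)=F_K(\lambda u)$, $M=M_K(\cdot,u)$, $w=w_K(u)$ and
$\ell=\ell_K(u)$. Let $0<\eps<\min(\theta,\pi)/w$ and
$\rho=|\ell|/w+2\eps$. For $t>0$ put
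$$r(t)=|t^\gamma g(it)-M(it)|,\qquad
E(t)=\sup_{|\zeta|\leq\rho}|t^\gamma g(it+\zeta)-M(it+\zeta)|.$$

Both $g$ and $M$ are Laplace transforms of measures on
$[-h_K(-u),h_K(u)]$. Take $\psi\in C_c^\infty(\RR)$ equal to $1$ on
this interval, and write
$e^{\zeta x}\psi(x)=\int k_\zeta(s)e^{-isx}ds$. Then
$$g(it+\zeta)=\int g(i(t-s))\,k_\zeta(s)\,ds,$$
and the same formula holds for $M$. For $|\zeta|\leq\rho$ we have
$|k_\zeta(s)|\leq C(1+|s|)^{-\gamma-3}$. Let $t\geq1$. The quantity
$|t^\gamma g(i(t-s))-M(i(t-s))|$ is at most $Cr(t-s)+C|s|/t$ for
$|s|\leq t/2$, and at most $Ct^\gamma$ for all $s$. Hence
$$E(t)\leq C\int_{|s|\leq t/2}\frac{r(t-s)}{(1+|s|)^{\gamma+3}}\,ds+\frac Ct,
\qquad \int_T^{2T}E\leq C\int_{T/2}^{4T}r+C.$$
By (\ref{scales}) and the Cauchy--Schwarz inequality, the last
expression is $o(T_j)$ for $T=2^pT_j$ with $p$ fixed.

The function $|M|$ has period $2\pi i/w$. So $|M|\geq c>0$ on all
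the circles of radius $\eps$ around the zeros of $M$. Let $\lambda$
be such a zero, with $\im\lambda>0$. Call it {\em good} if $E(t)<c$
for some $t$ with $|t-\im\lambda|\leq\eps$. In that case Rouch\'e's
Theorem shows that $g$ has exactly one zero at distance less than
$\eps$ from $\lambda$.

The points which are not good give disjoint intervals of length
$2\eps$ on which $E\geq c$. For each $p$, only $o(T_j)$ of them have
imaginary part in $[2^pT_j,2^{p+1}T_j]$. Only $O(2^pT_j+1)$ of them
have smaller imaginary part, with a constant independent of $p$. So
they form a thin set. By conjugation we have matched all of
$\Lambda(w,\ell)$, apart from a thin set, with distinct zeros of
$g$.

By Titchmarsh's Theorem \cite{Titchmarsh}, the Laplace transform of
an integrable function whose support spans an interval of length $w$
has $(w/\pi+o(1))R$ zeros in $|\lambda|\leq R$. The set
$\Lambda(w,\ell)$ has the same asymptotic count. So the unmatched
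zeros of $g$ also form a thin set.
\end{proof}

We end this Section with two elementary facts on progressions.

\begin{lemma}\label{lem-lists}
Let $(w_i,\ell_i)_{i\in I}$ and $(w'_i,\ell'_i)_{i\in J}$ be finite
lists such that
$\bigsqcup_I\Lambda(w_i,\ell_i)\approx\bigsqcup_J\Lambda(w'_i,\ell'_i)$.
Then the two lists are equal up to order.
\end{lemma}

\begin{proof}
For a bounded Lipschitz function $\varphi$ on $\RR$ and for
$\tau>0$, consider the mean
$$\mu(Z)=\lim_{j\to\infty}\frac1{T_j}\sum_{\lambda\in Z,\ 0<\im\lambda\leq T_j}
\varphi(\re\lambda)\,e^{i\tau\im\lambda}.$$
For $Z=\Lambda(w,\ell)$ it equals
$\frac w{2\pi}\varphi(\ell/w)e^{i\theta\tau/w}$ if $\tau/w\in\ZZ$,
and it is zero otherwise. The means of our two unions differ by
$O(\eps)$ for every $\eps>0$, so they are equal.

Cancel the pairs common to both lists. If something remains, let
$\tau$ be the smallest remaining first entry. Only the remaining
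pairs with first entry $\tau$ contribute to the means, and so
$$\sum_{w_i=\tau}\varphi(\ell_i/\tau)=\sum_{w'_i=\tau}\varphi(\ell'_i/\tau)$$
for all $\varphi$. Then the lists still have a common pair, which is
a contradiction.
\end{proof}

\begin{lemma}\label{lem-common}
Let $Z\approx\Lambda(w,\ell)$ and $Z'\approx\Lambda(w',\ell')$. If
$\ell/w\neq\ell'/w'$ or $w/w'\notin\QQ$, then $Z\cap Z'$ is thin.
\end{lemma}

\begin{proof}
Let $\eps>0$. Apart from a thin set, $Z\cap Z'$ is mapped
injectively, with displacement less than $\eps$, into the set of
points of $\Lambda(w,\ell)$ at distance less than $2\eps$ from
$\Lambda(w',\ell')$. If $\ell/w\neq\ell'/w'$, this set is empty for
small $\eps$. If $w/w'\notin\QQ$, its density is $O(\eps)$ by the
equidistribution of irrational rotations. Now let $\eps\to0$.
\end{proof}

\section{Negligible divisors}\label{sec-divisors}

Let $D$ be an effective divisor in $\CC^n$ which does not pass
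through $0$. There is an entire function $G$ with $\dv G=D$ and
$G(0)=1$. For $z\in\CC^n$ let $Z_D(z)$ be the set of zeros of
$\lambda\mapsto G(\lambda z)$. By Jensen's formula,
$$N_D(z):=\sum_{\lambda\in Z_D(z)}\log^+\frac1{|\lambda|}
=\frac1{2\pi}\int_0^{2\pi}\log|G(e^{i\phi}z)|\,d\phi.$$
So $N_D$ is nonnegative and plurisubharmonic, it is additive in $D$,
and $N_D(\lambda z)\leq N_D(z)$ for $|\lambda|\leq1$. Moreover
\begin{align}\label{count}
n_{Z_D(u)}(r)\log2\leq N_D(2ru).
\end{align}

\begin{definition}
The divisor $D$ is {\em negligible} if $N_D(T_jz)/T_j\to0$ locally
uniformly on $\CC^n$.
\end{definition}

Finite sums and subdivisors of negligible divisors are negligible.
By (\ref{count}), if $D$ is negligible then $Z_D(u)$ is thin for
every $u$. The next result is a converse. It is a variant, along a
sequence of scales, of the classical theorems of P. Lelong on the
growth of entire functions on complex lines (see
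\cite{Lelong-Gruman}).

\begin{proposition}\label{prop-negligible}
Let $0\leq D\leq\dv F_K$ for a convex body $K$. If $Z_D(u)$ is thin
for all $u$ in a set $\Omega\subset\Sph$ of positive measure, then
$D$ is negligible.
\end{proposition}

We use two standard facts from pluripotential theory.
\begin{enumerate}
\item[a)] If $p$ is the Minkowski functional of a balanced
pseudoconvex domain in $\CC^n$, then $\log p$ is plurisubharmonic or
identically $-\infty$ \cite[Sec. 2.2]{Jarnicki-Pflug}.
\item[b)] A compact set $X\subset\RR^n$ of positive Lebesgue measure
is not pluripolar in $\CC^n$, and so its Siciak extremal function is
locally bounded \cite[Ch. 5]{Klimek}. Thus there is a constant $C_X$
such that $\sup_{|z|\leq1}v\leq\sup_Xv+C_X$ for every
plurisubharmonic $v$ with $v(z)\leq\log^+|z|+O(1)$.
\end{enumerate}

\begin{proof}
By (\ref{growth}) we have $N_D(z)\leq N_{\dv F_K}(z)\leq C|z|$. For
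$u\in\Omega$ write $n(t)=n_{Z_D(u)}(t)$. By (\ref{count}),
$n(t)\leq C't$. Hence, for $0<\eta<r$,
$$N_D(rT_ju)=\int_0^{rT_j}\frac{n(t)}t\,dt\leq C'\eta T_j+n(rT_j)\log(r/\eta).$$
As $\eta$ is arbitrary, $N_D(rT_ju)=o(T_j)$ for every $r>0$.

Fix $\eps>0$. The set $U_j=\{z:N_D(T_jz)<\eps T_j\}$ is a balanced
pseudoconvex domain. Its Minkowski functional $p_j$ satisfies
$p_j(z)\leq C|z|/\eps$. We have just shown that $p_j\to0$ pointwise
on the real cone over $\Omega$. By Egorov's Theorem the convergence
is uniform on a compact set $X\subset\RR^n$ of positive measure. By
a) and b), it is uniform on the unit ball of $\CC^n$. So any given
ball is contained in $U_j$ for large $j$, as required.
\end{proof}

\begin{proposition}\label{prop-translate}
Let $F=\prod_{i\in I}F_{K_i}$ and $F'=\prod_{i\in J}F_{L_i}$ be
finite products of Laplace transforms of convex bodies. Assume that
$\dv F-\dv F'=D_+-D_-$ with $D_+$ and $D_-$ negligible. Then
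$\sum_JL_i$ is a translate of $\sum_IK_i$.
\end{proposition}

\begin{proof}
Let $h$ and $h'$ be the support functions of the two sums, and put
$v_j(z)=T_j^{-1}\log|F(T_jz)/F(0)|$. By (\ref{growth}),
$v_j(z)\leq h(\re z)$, and $v_j\to h$ pointwise on $\RR^n$. We apply
the compactness theorem for subharmonic functions \cite[Th.
4.1.9]{Hormander}. After passing to a subsequence, $v_j$ converges
in $L^1_{\rm loc}(\CC^n)$ to a subharmonic function $v$, and
$\limsup v_j\leq v$ everywhere. The inequality $v(z)\leq h(\re z)$
holds almost everywhere, and then everywhere by the sub-mean value
property. It follows that $v=h$ on $\RR^n$. Since $v(0)=0$ and
$v(z)\leq C|z|$, the mean of $|v|$ over the ball $|z|\leq r$ is at
most $2Cr$. We define $v'_j$ and $v'$ from $F'$ in the same way,
along a further subsequence.

Let $\dv G_\pm=D_\pm$ and $G_\pm(0)=1$. The subharmonic functions
$g^\pm_j(z)=T_j^{-1}\log|G_\pm(T_jz)|$ vanish at $0$. On a sphere
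centered at $0$ they have the same mean as $N_{D_\pm}(T_jz)/T_j$,
and this mean tends to zero. By Jensen's formula in $\RR^{2n}$, the
mass of $\Delta g_j^\pm$ on any compact set tends to zero. Since
$\Delta(v_j-v'_j)=\Delta g_j^+-\Delta g_j^-$, we get
$\Delta(v-v')=0$.

So $v=v'+H$ almost everywhere, with $H$ harmonic. Both sides are
subharmonic, and hence the equality holds everywhere. The mean of
$|H|$ over $|z|\leq r$ is $O(r)$, so $H$ is affine. Restricting to
$\RR^n$, we conclude that $h-h'$ is linear.
\end{proof}

\section{The case of a non-resonant family}\label{sec-local}

\begin{definition}
Let $K,L$ be convex bodies, and let $\Omega\subset\Sph$ be a set of
positive measure contained, up to a null set, in
$\Omega_K\cap\Omega_L$. We say that $K$ and $L$ are {\em resonant on
$\Omega$} if, for almost every $u\in\Omega$,
$$\frac{\ell_K(u)}{w_K(u)}=\frac{\ell_L(u)}{w_L(u)}\qquad\mbox{and}\qquad
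\frac{w_L(u)}{w_K(u)}\in\QQ.$$
\end{definition}

For fixed $\Omega$ this is an equivalence relation. Our first
uniqueness theorem is the following.

\begin{theorem}\label{th-local}
Let $K_1,\ldots,K_m$ be convex bodies in $\RR^n$ such that
$\Omega=\Omega_{K_1}\cap\cdots\cap\Omega_{K_m}$ has positive
measure. Assume that any two of them which are resonant on $\Omega$
are translates of each other. Then $(K_1,\ldots,K_m)$ is determined.
\end{theorem}

The proof has two parts. Sections \ref{sec-zeros} and
\ref{sec-divisors} allow us to treat the resonance classes one at a
time. Within a class we apply the Brunn--Minkowski inequality.

\subsection{Separation of the resonance classes}

Assume only that $\Omega=\bigcap\Omega_{K_i}$ has positive measure,
and let $L_1,\ldots,L_m$ satisfy (\ref{conv}). By
(\ref{invariants}), almost every $u\in\Omega$ belongs to all the
sets $\Omega_{L_i}$. So resonance on $\Omega$ divides the list
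$K_1,\ldots,K_m,L_1,\ldots,L_m$ into classes. We fix the sequence
$T_j$ of Notation \ref{not-scales} for these $2m$ bodies.

\begin{proposition}\label{prop-classes}
Let the bodies $K_i$ $(i\in I)$ and $L_i$ $(i\in J)$ form one class.
Then:
\begin{enumerate}
\item[i)] For almost every $u\in\Omega$, the lists
$(w_{K_i}(u),\ell_{K_i}(u))_{i\in I}$ and
$(w_{L_i}(u),\ell_{L_i}(u))_{i\in J}$ are equal up to order. In
particular $|I|=|J|$.
\item[ii)] $\sum_JL_i$ is a translate of $\sum_IK_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D_{ik}=\min(\dv F_{K_i},\dv F_{L_k})$, where the minimum of the
multiplicities is taken on each irreducible hypersurface. An entire
function with divisor $D_{ik}$ divides both transforms. Hence
$Z_{D_{ik}}(u)\subset Z_{K_i}(u)\cap Z_{L_k}(u)$ for all $u$.
Suppose that $K_i$ and $L_k$ are not resonant on $\Omega$. By
Proposition \ref{prop-zeros} and Lemma \ref{lem-common},
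$Z_{D_{ik}}(u)$ is thin for $u$ in a set of positive measure. By
Proposition \ref{prop-negligible}, $D_{ik}$ is negligible.

Put $F=\prod_IF_{K_i}$ and $F'=\prod_JF_{L_i}$. Write
$\dv F-\dv F'=D_+-D_-$, with $D_\pm$ effective and without common
component. By (\ref{conv}) we also have
$$D_+-D_-=\sum_{k\notin J}\dv F_{L_k}-\sum_{i\notin I}\dv F_{K_i}.$$
Consequently
$$D_+\leq\min\Bigl(\sum_{i\in I}\dv F_{K_i},\ \sum_{k\notin J}\dv F_{L_k}\Bigr)
\leq\sum_{i\in I,\ k\notin J}D_{ik}.$$
So $D_+$ is negligible, and by symmetry $D_-$ is negligible too. For
every $u$ we have
$$Z_{D_-}(u)\sqcup\bigsqcup_IZ_{K_i}(u)=Z_{D_+}(u)\sqcup\bigsqcup_JZ_{L_i}(u),$$
and the sets $Z_{D_\pm}(u)$ are thin. Part {\em i)} now follows from
Proposition \ref{prop-zeros} and Lemma \ref{lem-lists}. Part {\em
ii)} follows from Proposition \ref{prop-translate}.
\end{proof}

\subsection{Comparison of volumes}

\begin{lemma}\label{lem-volume}
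In the situation of Proposition \ref{prop-classes}, assume that the
bodies $K_i$ $(i\in I)$ are translates of one body $K$. Then
$\prod_JV(L_i)\leq\prod_IV(K_i)$. If equality holds, all the $L_i$
$(i\in J)$ are translates of $K$.
\end{lemma}

\begin{proof}
Let $r=|I|=|J|$. The sum $\sum_JL_i$ is a translate of $rK$. The
inequality of the means and the Brunn--Minkowski inequality
\cite[Th. 7.1.1]{Schneider} give
$$\prod_JV(L_i)^{1/(rn)}\leq\frac1r\sum_JV(L_i)^{1/n}
\leq\frac1rV\Bigl(\sum_JL_i\Bigr)^{1/n}=V(K)^{1/n}.$$
In the case of equality the $L_i$ are homothetic and have the same
volume. Then they are translates of each other, and hence of $K$.
\end{proof}

\begin{proof}(\textbf{Theorem \ref{th-local}})
Lemma \ref{lem-volume} applies to every class. By
(\ref{invariants}), the product of the resulting inequalities is an
equality. So each of them is an equality. Since $|I|=|J|$ in each
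class, the theorem follows.
\end{proof}

\section{The case of bodies curved almost everywhere}\label{sec-curved}

We call a convex body $K$ {\em curved} if $f_K>0$ almost everywhere.
A body which has a ball as a Minkowski summand is curved, and so is
every body with $C^2$ boundary. For curved bodies, {\em resonant}
means resonant on $\Sph$. Here we can also treat resonant bodies.

\begin{theorem}\label{th-curved}
Let $K_1,\ldots,K_m$ be curved convex bodies in $\RR^n$. Then:
\begin{enumerate}
\item[i)] Any convex bodies $L_1,\ldots,L_m$ satisfying (\ref{conv})
are curved, and they can be renumbered so that $w_{L_i}=w_{K_i}$
everywhere and $\ell_{L_i}=\ell_{K_i}$ almost everywhere.
\item[ii)] The family $(K_1,\ldots,K_m)$ is determined if any two
resonant members are either translates of each other or both
centrally symmetric.
\end{enumerate}
\end{theorem}

We first give a simpler description of resonance.

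\begin{lemma}\label{lem-proportional}
Two curved bodies $K,L$ are resonant if and only if there is a
rational number $q>0$ such that $w_L=qw_K$ everywhere and
$\ell_L=q\ell_K$ almost everywhere.
\end{lemma}

\begin{proof}
Assume that $K$ and $L$ are resonant. The function $w_L/w_K$ is
Lipschitz on the connected manifold $\Sph$. Its gradient vanishes
almost everywhere on each level set, and countably many level sets
cover almost all of $\Sph$. So it is a rational constant $q$, and
then $\ell_L=q\ell_K$ almost everywhere. The converse is clear.
\end{proof}

\begin{proof}(\textbf{Theorem \ref{th-curved}})
{\em i)} The $L_i$ are curved by (\ref{invariants}). By Lemma
\ref{lem-proportional}, the pairs of functions $(w,\ell)$ of the
members of one class are constant multiples of a single pair.
Proposition \ref{prop-classes} {\em i)}, used at one point $u$,
shows that the multipliers of the $K_i$ $(i\in I)$ and those of the
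$L_i$ $(i\in J)$ agree up to order.

{\em ii)} Renumber the $L_i$ as in {\em i)}, so that $I=J$ in each
class. By hypothesis, the $K_i$ of a given class are all translates
of one body, or they are all centrally symmetric. In the first case
we use Lemma \ref{lem-volume}. In the second case $K_i$ is a
translate of $\frac12(L_i-L_i)$, because the two bodies are
centrally symmetric and have the same width. The Brunn--Minkowski
inequality then gives $V(L_i)\leq V(K_i)$. Equality forces $L_i$ to
be centrally symmetric, and hence a translate of $K_i$. By
(\ref{invariants}), equality holds in all these inequalities.
\end{proof}

\begin{corollary}\label{cor-all}
Let $H,K\subset\RR^n$ be convex bodies of class $C^2_+$. Then
$g_{H,K}$ determines $(H,K)$ up to trivial associates, among all
pairs of convex bodies, in each of the following cases:
\begin{enumerate}
\item[i)] There is no rational number $q>0$ such that
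\begin{align}\label{exception}
w_K=q\,w_H\qquad\mbox{and}\qquad\ell_K=-q\,\ell_H.
\end{align}
This holds in particular if $H-H$ and $K-K$ are not homothetic.
\item[ii)] One of the two bodies is centrally symmetric.
\item[iii)] $K$ is homothetic to $H$ or to $-H$.
\end{enumerate}
\end{corollary}

\begin{proof}
We apply Theorem \ref{th-curved} {\em ii)} to $(H,-K)$. Since
$\ell_{-K}=-\ell_K$, these bodies are resonant exactly when
(\ref{exception}) holds. This proves {\em i)}, and in the other two
cases we may assume (\ref{exception}).

A body $L$ of class $C^2_+$ has $\ell_L=0$ if and only if
$S_L=S_{-L}$. By Minkowski's uniqueness theorem \cite[Th.
8.1.1]{Schneider}, this means that $L$ is centrally symmetric. So in
case {\em ii)} both bodies are centrally symmetric. In case {\em
iii)} the ratio of the homothety is $q$, and $\ell_K=\pm\ell_H$.
Then (\ref{exception}) gives $\ell_H=\ell_K=0$, unless $q=1$ and
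$-K$ is a translate of $H$.
\end{proof}

\begin{remark}
For $H=K$, case {\em iii)} shows that in every dimension a body of
class $C^2_+$ is determined by its covariogram, up to translation
and reflection, among all convex bodies. In \cite{Bianchi-Cn} this
is proved within the class $C^{r(n)}_+$, where $r(n)\geq8$ grows
with $n$. For $n\leq3$ it is contained in \cite{Averkov-Bianchi} and
\cite{LLSY}.
\end{remark}

\section{The case of dimension three}\label{sec-three}

We call a convex body {\em pinched} if it has a ball as a Minkowski
summand and is itself a summand of a ball. Bodies of class $C^2_+$
are pinched \cite[Sec. 3.2]{Schneider}, and pinched bodies are
curved. For these bodies, in low dimension, no condition on
resonance is needed.

\begin{theorem}\label{th-three}
Let $n\in\{2,3\}$. Every finite family of pinched convex bodies in
$\RR^n$ is determined.
\end{theorem}

\begin{corollary}\label{cor-three}
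Let $H,K\subset\RR^3$ be convex bodies of class $C^2_+$. If $H',K'$
are any convex bodies with $g_{H',K'}=g_{H,K}$, then $(H',K')$ is a
trivial associate of $(H,K)$.
\end{corollary}

In view of Theorem \ref{th-curved} {\em i)}, we have to recover a
body from the pair $(w,\ell)$. This leads to a linear elliptic
equation with measurable coefficients, to which the following result
applies.

\begin{theorem}{\rm \cite[Th. 1.1]{HNY}}\label{th-HNY}
Let $B(x)$ be a measurable field of symmetric matrices on $\RR^3$
with eigenvalues in $[c,c^{-1}]$ for some $c>0$. Let
$d\in W^{2,2}_{\rm loc}(\RR^3)$ be positively homogeneous of degree
one. If $\tr(B\,D^2d)=0$ almost everywhere, then $d$ is linear.
\end{theorem}

\begin{proof}(\textbf{Theorem \ref{th-three}})
Let $K_1,\ldots,K_m$ be pinched and let $L_1,\ldots,L_m$ satisfy
(\ref{conv}). Renumber the $L_i$ as in Theorem \ref{th-curved} {\em
i)}.

{\em Step 1.} We show that the $L_i$ inherit enough regularity. The
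body $\sum L_i=\sum K_i$ is a summand of a ball, say of radius $r$.
Let $h$ be the support function of any of the $2m$ bodies. Then $h$
and $r|x|-h$ are convex, so $0\leq D^2h\leq rD^2|x|$ in the sense of
distributions. Hence $D^2h$ is a function bounded by $C/|x|$. For
$n=3$ this gives $h\in W^{2,2}_{\rm loc}(\RR^3)$.

It also follows that all the eigenvalues of $R_{K_i}(u)$ and
$R_{L_i}(u)$ are at most $r$. Those of $R_{K_i}(u)$ are bounded away
from zero, since $K_i$ has a ball as a summand. By
(\ref{invariants}), $\prod\det R_{L_i}=\prod\det R_{K_i}$ almost
everywhere. So there is $c>0$ such that, for almost every $u$, the
eigenvalues of all these matrices lie in $[c,r]$.

{\em Step 2.} Fix $i$ and write $K=K_i$, $L=L_i$ and $d=h_L-h_K$.
Since $w_K=w_L$, the function $d$ is odd, and so is its Hessian. For
almost every $u\in\Sph$ put
$$P=R_K(u),\qquad Q=R_K(-u),\qquad X=D^2d(u)_{|u^\perp}.$$
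Then $R_L(u)=P+X$ and $R_L(-u)=Q-X$. The equality
$\ell_K(u)=\ell_L(u)$ says that the function
$$s\longmapsto\log\det(P+sX)-\log\det(Q-sX)$$
takes the same value at $s=0$ and $s=1$. Integrating its derivative,
we obtain
$$\tr(B_0(u)X)=0,\qquad B_0(u)=\int_0^1\bigl((P+sX)^{-1}+(Q-sX)^{-1}\bigr)\,ds.$$
By Step 1 the eigenvalues of $B_0(u)$ lie in $[2/r,2/c]$.

If $n=2$, then $X$ is a number, so $X=0$ and $d$ is linear. If
$n=3$, put $u=x/|x|$ and let $B(x)$ be equal to $B_0(u)$ on
$u^\perp$ and to the identity on $\RR u$. By homogeneity, $D^2d(x)$
annihilates $u$ and equals $X/|x|$ on $u^\perp$. Hence
$\tr(B\,D^2d)=0$ almost everywhere, and $d$ is linear by Theorem
\ref{th-HNY}. In both cases $L$ is a translate of $K$.
\end{proof}

\begin{remark}
The dimension enters only through Theorem \ref{th-HNY}, which fails
in $\RR^4$ (see \cite{HNY}). For $n\geq4$ we do not know whether
every pair of class $C^2_+$ is determined. An exception would have
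to satisfy (\ref{exception}) and to fall outside cases {\em ii)} and
{\em iii)} of Corollary \ref{cor-all}.
\end{remark}

\section*{Conclusions}
1) The cross covariogram problem has a positive answer for all pairs
of convex bodies of class $C^2_+$ in $\RR^3$, with no assumption on
the competing pair (Corollary \ref{cor-three}). More generally, for
$n\leq3$ a convolution of $m$ indicator functions of pinched bodies
has only one factorization into $m$ indicator functions of convex
bodies, up to order and translations (Theorem \ref{th-three}).

2) In every dimension, such a convolution of curved bodies
determines the width and the antipodal curvature ratio of each
factor. It determines the factors themselves when resonance occurs
only between translates or between centrally symmetric bodies
(Theorem \ref{th-curved}, with the local form in Theorem
\ref{th-local}). Among pairs of class $C^2_+$, only those with
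$n\geq4$ which satisfy (\ref{exception}) can remain undecided.

\end{document}
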